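\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\def\leq{\leqslant}
\def\geq{\geqslant}

\begin{document}

\title{The existence of cyclic $(v,k,1)$-designs\\ beyond a polynomial threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The spectrum of cyclic $(v,k,1)$-designs was determined by Peltesohn for $k=3$ and by Zhang, Feng and Wang for $k=4$. We prove that there is an absolute constant $C$ such that, for every $k\geq3$ and every $v\geq k^C$, a cyclic $(v,k,1)$-design exists if and only if $v\equiv1,k\pmod{k(k-1)}$. The threshold is best possible up to the value of $C$.
\end{abstract}

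\noindent{\bf Keywords}: cyclic design; difference family; optical orthogonal code; absorption

\section{Introduction}

A {\em $(v,k,1)$-design} consists of $v$ points and a family of $k$-sets of points, called {\em blocks}, such that any two points lie in exactly one block. It is {\em cyclic} if its points can be identified with $\Z_v$ so that every translate of a block is a block. This forces $v\equiv1,k\pmod{k(k-1)}$. The existence problem has been solved for two block sizes, by Peltesohn in 1939 and by Zhang, Feng and Wang in 2022.

\begin{Theorem}\label{thm:known}{\rm\cite{Pel,ZFW}}
For $k\in\{3,4\}$, a cyclic $(v,k,1)$-design exists if and only if $v\equiv1,k\pmod{k(k-1)}$ and $(v,k)\notin\{(9,3),(16,4),(25,4),(28,4)\}$.
\end{Theorem}

The case $k\geq5$ was posed as an open problem in \cite{ZFW}. The method of that paper has since been applied to optical orthogonal codes \cite{ZCF}, relative difference families \cite{ZZC,Zhao} and perfect difference families \cite{Liu}, all with block size four. For general $k$, Wilson \cite{W72} obtained cyclic designs of every prime order $v\equiv1\pmod{k(k-1)}$ with $v>\binom k2^{k(k-1)}$, and Buratti and Pasotti \cite{BP} lowered the bound to $\binom k2^{2k}$. Recursive constructions \cite{Bur} give composite orders with suitable factors. Approximate solutions for fixed $k$ and arbitrary large $v$ were studied by Chee \cite{Chee}.

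Our main result covers all block sizes, assumes nothing about the factors of $v$, and has a threshold polynomial in $k$.

\begin{Theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all $k\geq3$ and $v\geq k^C$, a cyclic $(v,k,1)$-design exists if and only if $v\equiv1,k\pmod{k(k-1)}$.
\end{Theorem}

By the Bruck--Ryser theorem, the admissible order $k^2-k+1$ carries no design for infinitely many $k$. So the threshold is best possible up to the value of $C$. Our $C$ is very large, and unlike Theorem \ref{thm:known}, our result does not determine the small exceptions for any particular $k$.

We deduce Theorem \ref{thm:main} from a characterization of all sufficiently sparse leaves of cyclic difference packings (Theorem \ref{thm:leave}). It also gives the exact size of optimal optical orthogonal codes \cite{CSW} in the same range.

\begin{Theorem}\label{thm:OOC}
There is an absolute constant $C$ such that, for all $k\geq3$ and $v\geq k^C$, a largest $(v,k,1)$-optical orthogonal code has $\lfloor\frac{v-1}{k(k-1)}\rfloor$ codewords, unless $k$ is odd, $v\equiv2\pmod{k(k-1)}$ and $v\equiv4,6\pmod8$, in which case it has one codeword fewer.
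\end{Theorem}

\section{Preliminaries}

Write $[a]=\{0,\ldots,a-1\}$ and $K=\binom k2$. Block sizes are at least $3$, and all constants implied by $O(\cdot)$ and $\Theta(\cdot)$ are absolute.

A {\em $(v,k,1)$-cyclic difference packing} (CDP) is a family of $k$-subsets of $\Z_v$, called {\em base blocks}, in which no residue occurs twice as a difference of two distinct points of a base block. Its {\em leave} is the set of residues that do not occur. A $(v,k,1)$-optical orthogonal code is the set of characteristic vectors of the base blocks of a $(v,k,1)$-CDP (see \cite{Yin}). The next lemma is standard (cf.\ \cite{CM}).

\begin{Lemma}\label{lem:design}
A cyclic $(v,k,1)$-design exists if and only if there is a $(v,k,1)$-CDP whose leave is a subgroup of order $1$ or $k$.
\end{Lemma}

\begin{proof}
Given the CDP, take all translates of the base blocks, and of the leave if it has order $k$. Conversely, suppose that a block $B\ni0$ has a nontrivial stabilizer $H$. For $x\in B$, both $B$ and $B-x$ contain $H$, so they coincide. Thus $B=H$ is the subgroup of order $k$. Representatives of the orbits of length $v$ form the required CDP.
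\end{proof}

A {\em $K_n$-packing} of a graph is a family of edge-disjoint $n$-cliques. It is a {\em $K_n$-decomposition} if it covers every edge. A {\em transversal design} TD$(n,t)$ is a $K_n$-decomposition of the complete $n$-partite graph with parts of size $t$. Equivalently, it is a family of $n$-tuples over a $t$-set in which any two positions display every ordered pair once. We use the following known results.

\begin{Lemma}\label{lem:known}
\begin{itemize}
\item[$(1)$] A TD$(n,t)$ exists for every prime power $t\geq n$. There is an absolute constant $C_0$ such that it exists for every integer $t\geq n^{C_0}$ {\rm\cite{CES}}.
\item[$(2)$] {\rm\cite{Singer}} For every prime power $q$ there is a $(q+1)$-subset of $\Z_{q^2+q+1}$, called a Singer set, in which every nonzero residue occurs exactly once as a difference.
\item[$(3)$] {\rm\cite{LMP}} Let $G$ be a nontrivial finite abelian group of exponent $e$, and let $B_1,\ldots,B_t$ be generating sets with $t>2e\ln\log_2|G|$. Then every element of $G$ equals $\sum_i\sum_{a\in A_i}a$ for some subsets $A_i\subseteq B_i$.
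\end{itemize}
\end{Lemma}

\begin{Lemma}\label{lem:rec}
If $t\geq n^{C_0}$, then $K_{n^jt}$ has a $K_n$-packing whose uncovered edges form $n^j$ disjoint copies of $K_t$.
\end{Lemma}

\begin{proof}
Use a TD$(n,n^{j-1}t)$ and apply induction inside each part.
\end{proof}

The following labelling, suggested by Blom's key distribution scheme \cite{Blom}, is our basic tool. Let $Q>3$ be a prime, let $E$ be a finite vector space over $\F_Q$, and put $W(E)=\F_Q\times E\times E$. An ordered pair of elements $y=(s,\kappa,\lambda)$ and $y'=(s',\kappa',\lambda')$ is {\em proper} if $s\neq s'$. In that case put
$$\mu(y,y')=\mu(y',y)=\lambda+\lambda'-2\,\frac{\kappa-\kappa'}{s-s'}\in E.$$
The {\em orbit} of a tuple over $W(E)$ is the family of its images under the maps
\begin{equation}\label{eq:maps}
(s,\kappa,\lambda)\mapsto\bigl(\alpha+\beta s,\ \beta(\kappa+P(s)),\ \lambda+P'(s)\bigr),
\end{equation}
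where $\alpha\in\F_Q$, $\beta\in\F_Q^*$, and $P$ is a polynomial of degree at most $2$ with coefficients in $E$.

\begin{Lemma}\label{lem:orbit}
If $(y_i,y_j)$ is proper, then positions $i,j$ of the orbit of $(y_1,\ldots,y_n)$ run exactly once through the proper pairs $(y,y')$ with $\mu(y,y')=\mu(y_i,y_j)$. The maps with $(\alpha,\beta)=(0,1)$ give those pairs that have the same first coordinates as $(y_i,y_j)$.
\end{Lemma}

\begin{proof}
The maps preserve $\mu$, since $P'(s)+P'(s')=2(P(s)-P(s'))/(s-s')$. Given a target pair, its first coordinates determine $\alpha$ and $\beta$. Three further coordinates determine $P(s)$, $P(s')$ and $P'(s)$, and hence a unique $P$. The remaining coordinate is then correct because the values of $\mu$ agree.
\end{proof}

\section{Constructions for cyclic difference packings}

In Section \ref{sec:approx} we cover almost all of $\Z_v$ by base blocks whose size is a small power of $v$. In Section \ref{sec:graph} we decompose nearly complete graphs into $k$-cliques. In Section \ref{sec:exact} we cover the missing differences greedily, correct the degrees in what remains of the large base blocks, and decompose these remainders.

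\subsection{Packings with large blocks and a small leave}\label{sec:approx}

We first show that labels can be prescribed freely when the points have boundedly many types. The use of hyperplanes for this purpose goes back to Wilson \cite{W74}. Fix $\ell$, and let $E$ consist of the pairs $(\zeta,P)$, where $\zeta\in\F_Q$ and $P$ is a polynomial over $\F_Q$ of degree less than $\binom{\ell+1}2$. For a proper pair with $\mu(y,y')=(\zeta,P)$, put
$$\mu^+(y,y')=P(\zeta),\qquad\mu^-(y,y')=(s-s')P(\zeta).$$
Then $\mu^+$ is symmetric, $\mu^-$ is antisymmetric, and each takes all values in $\F_Q$ equally often.

\begin{Lemma}\label{lem:types}
Let $Q>\max\{n,2^{\ell+1}\}$, and let each $i\in[n]$ have a type $a_i\in[\ell]$. For each unordered pair $p$ of possibly equal types, choose a sign and elements $g_i^p\in\F_Q$ $(i\in[n])$. Then there is a family of $n$-tuples over $W(E)$ in which any two positions $i,j$ run exactly once through the proper pairs with
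$$\mu^\pm(y,y')=g_i^p\pm g_j^p,$$
where $p=\{a_i,a_j\}$ and $\pm$ is the sign of $p$.
\end{Lemma}

\begin{proof}
Choose $\epsilon_a^p\in\F_Q$ such that $\epsilon_a^p+\epsilon_b^p=0$ exactly when $\{a,b\}=p$. If $p$ has two distinct members, use $1,-1$ on them and $2$ elsewhere. Otherwise use $0$ on its member and $1$ elsewhere.

Take any $\alpha,t\in\F_Q$, any $\beta\in\F_Q^*$, and any $(\theta_p)_p$ over $\F_Q$ with $\sum_p\theta_p=0$. The elements $\zeta_{\{a,b\}}=2^a+2^b+2t$ are distinct, so we may define polynomials $R_i,P_i$ by
$$\bigl(R_i(\zeta_p),P_i(\zeta_p)\bigr)=\begin{cases}(0,\ \epsilon_{a_i}^p\theta_p+g_i^p)&\text{if $p$ has sign $+$},\\ (-g_i^p/2,\ \epsilon_{a_i}^p\theta_p)&\text{if $p$ has sign $-$}.\end{cases}$$
Put $y_i=(\alpha+\beta i,\,(0,R_i),\,(2^{a_i}+t,P_i))$, and include the images of $(y_i)_i$ under those maps \eqref{eq:maps} that fix the first coordinate.

For $p=\{a_i,a_j\}$ we have $\mu(y_i,y_j)=(\zeta_p,P)$, where $P(\zeta_p)$ has the required value. As $t$ varies, $\zeta_p$ runs through $\F_Q$. For $p'\neq p$, the value $P(\zeta_{p'})$ is a nonconstant affine function of $\theta_{p'}$, and these $\theta_{p'}$ are unconstrained. So for fixed $\alpha,\beta$, each permitted value of $\mu$ occurs once. Finally, $(\alpha+\beta i,\alpha+\beta j)$ runs once through the pairs of distinct elements of $\F_Q$. Now apply Lemma \ref{lem:orbit}.
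\end{proof}

We shall transfer a product of Singer sets, with moduli $m_j$, to the unrelated modulus $v$. Li, Li and Luo \cite{LLL} recently made such a transfer for difference bases by analysing borrows. We need a packing and a power saving, and we use a different mechanism. Going once round $\Z_v$ shifts the residue modulo each $m_j$, which destroys its label. We arrange that a shifted residue is never consulted. The partition of $\{0,1\}^3$ used for this in Step 2 is known from the study of processes without causal order \cite{BW}.

\begin{Theorem}\label{thm:approx}
There is an absolute constant $c>0$ such that, whenever $3\leq n\leq v^c$, there is a $(v,n,1)$-CDP whose leave has at most $v^{1-c}$ elements.
\end{Theorem}

\begin{proof}
Since $c$ will be small, we may assume that $v$ is large.

\medskip\noindent{\bf Step 1: parameters.}
Put $r=10^6$, $N=4r+2$ and $J=\{0,\ldots,r\}\times\{1,2,3\}$. We call $\{h\}\times\{1,2,3\}$ the {\em $h$-th triple}, and read its second index modulo $3$. By Dirichlet's approximation theorem, for each $h$ there are an even integer $g_h$ with $2\leq g_h\leq2000$ and an integer $t_h$ such that
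$$|g_h(2h+1)/N-t_h|\leq10^{-3}.$$
We take $g_0=g_r=2$, $t_0=0$ and $t_r=1$. For $j=(h,i)\in J$ and $b\in\Z$, put
$$g_j=g_h,\qquad t_j=t_h,\qquad\varphi_j(b)=\lfloor g_hb/N+i/3\rfloor.$$

Let $1\leq h\leq r$ and $b\in[N]$. An index $j$ in triple $h-1$ or $h$ is {\em shifted for $(h,b)$} if $\varphi_j(b+e)-\varphi_j(b)\neq t_j$ for some $e\in\{2h-1,2h\}$. For these $e$ we have $|g_je/N-t_j|<0.002$. So if $j=(h',i)$ is shifted, then $g_jb/N+i/3$ is within $0.002$ of an integer. Hence each of the two triples contains at most one shifted index. Moreover, $g_jb/N$ is equidistributed on a subgroup of $\mathbb R/\Z$ of order greater than $2000$. Thus, for each $h$, at most $6\cdot0.0045N<N/16$ values of $b$ have a shifted index.

Fix distinct large absolute integers $\nu_j$ $(j\in J)$, and put $A=2\sum_j3^{\nu_j}$. Choose $z=2^{2a+1}$ with $z^{A+1}\leq v<(4z)^{A+1}$, and set
$$q_j=z^{3^{\nu_j}},\quad m_j=q_j^2+q_j+1,\quad m=\prod_jm_j,\quad\delta=\Bigl\lfloor\frac v{mN}\Bigr\rfloor,\quad M=N\delta.$$
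Then $\delta=\Theta(z)$ and $0\leq v-mM=O(m)$. As $q_j\equiv2\pmod3$, we have $3\nmid m_j$, so $z$ has order $3^{\nu_j+1}$ modulo every prime factor of $m_j$. Therefore the $m_j$ are pairwise coprime and have no prime factor below $2000$.

Choose a prime $Q$ between $z^2$ and $2z^2$, and let $W=W(E)$ be as in Lemma \ref{lem:types} with $\ell=2N$. Since the $\nu_j$ are large, $q_j\geq z|W|$. Let $I_j$ be a set of size $\lfloor(q_j+1)/|W|\rfloor$, and put $V_j=W\times I_j$ and $V=\prod_jV_j$. Fix an injection $a_j:V_j\to[m_j]$ into a Singer set. Properness and $\mu^\pm$ are defined on $V_j$ by ignoring $I_j$.

By coprimality there are $\rho_j\in[m_j]$ and an integer $\rho=O(1)$ with $v=m(M+\rho)+\sum_j(m/m_j)\rho_jg_j$. For $x\in\Z$ and $y\in V$, define
$$\psi(x,y)=m\bigl(x+\lfloor\rho b/N\rfloor\bigr)+\sum_j\frac m{m_j}\bigl(a_j(y_j)+\rho_j\varphi_j(b)\bigr),\quad\text{where }b=\lfloor x/\delta\rfloor.$$
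Then $\psi(x+M,y)=\psi(x,y)+v$, so $\psi$ induces a map $\Z_M\times V\to\Z_v$. Also $\psi(x,y)=m(x+O(1))$ for $0\leq x<2M$.

\medskip\noindent{\bf Step 2: labels.}
Let $\Lambda=\{0,1\}\times[N]\times[2\delta]\times[\lfloor(Q-1)/(4M)\rfloor]$, so that $Q-O(z)\leq|\Lambda|<Q$. The first three components are called the {\em bit}, the {\em tag} and the {\em position}. We embed $\Lambda$ in $\F_Q$ in two ways. For reading $\mu^+$, we use an embedding in which increasing the position by $1$ adds $1$. For reading $\mu^-$, we use one in which adding $\delta$ to the position modulo $2\delta$ is negation. This is possible because that operation is an involution without fixed points.

The {\em label} of $(y,y')\in V^2$ is the vector in $\LL=\Lambda^J$ whose $j$-th entry is $\mu^-(y_j,y_j')$ for $j$ in triple $r$, and $\mu^+(y_j,y_j')$ otherwise. The {\em symmetric label} uses $\mu^+$ for all $j$. Each is defined only when all its entries exist and lie in $\Lambda$.

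For $l\in\LL$, put $\chi_h(l)=i\in\{1,2,3\}$ if the entries $(h,i+1)$ and $(h,i+2)$ have bits $0$ and $1$ respectively. Put $\chi_h(l)=0$ if the three bits in triple $h$ are equal. Exactly one of these four cases occurs. Call the entry $(h,\chi_h(l)+1)$ {\em active}. Let $c_h(l)$ be its tag and $\sigma_h(l)$ its position, and put
$$f_h(l)=\delta-1-\min\{\sigma_h(l),\,2\delta-1-\sigma_h(l)\}.$$
For uniformly random $l$, the triples $(\chi_h,c_h,f_h)$ are independent and uniform on $[4]\times[N]\times[\delta]$. The essential property is:
\begin{equation}\label{eq:blind}
\text{if $\chi_h(l)=i\neq0$, then changing the entry $(h,i)$ changes none of $\chi_h,c_h,f_h$.}
\end{equation}

Put $S=|\LL|/(N\delta^2)$ and $\Omega=[\delta]\times[S]$. We fix three kinds of bijections.

For $1\leq h\leq r$, the values of $(\chi_{h-1},\chi_h,c_h)$ split $\LL$ into $16N$ equal pieces. Give $16$ pieces to each $b\in[N]$, in such a way that $\chi_{h'}=i$ on all of them whenever $(h',i)$ is shifted for $(h,b)$. This is possible because fewer than $N/16$ values of $b$ are constrained, and each value of $(\chi_{h-1},\chi_h)$ has $N$ pieces. Let $\LL_{h,b}$ be the union of the pieces given to $b$. Choose a bijection $\pi_{h,b}:[\delta]\times[\delta]\times[S]\to\LL_{h,b}$ whose first two arguments are the values of $f_{h-1}$ and $f_h$.

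Let $\LL^+=\{l:\sigma_r(l)<\delta\}$. Choose a bijection $\pi:[\delta]\times[N/2]\times\Omega\to\LL^+$ whose first argument is the value of $f_r$.

A {\em string} is a set of $2\delta$ vectors of $\LL$ that differ only in the position of the active entry of triple $0$. There are $N|\Omega|/2$ strings. Match the pairs $(b,\omega)\in[N]\times\Omega$ with the pairs consisting of a string and a number $\epsilon\in\{0,1\}$.

\medskip\noindent{\bf Step 3: links.}
Let $\omega=(\tau,\theta)\in\Omega$. A point $b\delta+\xi$ of $\Z_M$, with $\xi\in[\delta]$, is {\em low} if $\xi<\delta-\tau$ and {\em high} otherwise. Its {\em type} records $b\bmod N$ and whether it is low. Consider distinct points
$$x'=b\delta+\xi',\qquad x=(b+e)\delta+\xi\qquad(b\in[N],\ \xi,\xi'\in[\delta]).$$
We call $(\omega,x,x',y,y')$ and its reverse $(\omega,x',x,y',y)$ {\em links} in the following cases.
\begin{itemize}
\item[(a)] $e=0$, and the symmetric label of $(y,y')$ is the member of the string matched with $(b,\omega)$ that has $\sigma_0=\xi+\xi'+\epsilon$.
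\item[(b)] $e\in\{2h-1,2h\}$ with $1\leq h\leq r$, and the label of $(y,y')$ is $\pi_{h,b}(\xi',\tau,\theta)$ if $e=2h-1$ and $x$ is low, and $\pi_{h,b}(\tau,\xi',\theta)$ otherwise.
\item[(c)] $e=N/2$, $b<N/2$, and the label of $(y,y')$ is $\pi(\xi',b,\omega)$.
\end{itemize}
For each $\omega$, every unordered pair of points receives exactly one prescription. Each $(\omega,x,x')$ therefore belongs to the same number of links, and this number is at most $\prod_j(m_j/Q)\leq m/|\LL|$. Since $|\Omega|=|\LL|/M$, there are at most $mM\leq v$ links. The {\em difference} of a link is $\psi(x,y)-\psi(x',y')\in\Z_v$.

\medskip\noindent{\bf Step 4: all but $O(v/z)$ residues are differences of links.}
By symmetry it suffices to consider integers $d$ with $0\leq d\leq v/2$. For $j\in J$ and $0\leq t\leq2000$, there is at most one pair $p_j(t)=(y_j,y'_j)$ of distinct elements of $V_j$ with
$$(m/m_j)\bigl(a_j(y_j)-a_j(y'_j)+\rho_jt\bigr)\equiv d\pmod{m_j}.$$
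Discard $d$ unless all these pairs exist, are proper, and have both $\mu^+$ and $\mu^-$ in $\Lambda$. As $|V_j|\geq(1-1/z)q_j$, this discards $O(v/z)$ values.

Let $l^0$ be the label of $(p_j(t_j))_j$, and put $F_h=f_h(l^0)$ and $u_0=d/m$. Call the numbers
$$e\delta,\qquad e\delta-F_h,\qquad e\delta-F_{h-1}-F_h\qquad(0\leq e\leq N/2,\ \text{all }h)$$
{\em critical}. There are $O(1)$ of them, and they depend only on $d\bmod m$. Discard $d$ if $u_0$ is within a large absolute constant of a critical number. This discards $O(m)=O(v/z)$ further values.

Given $b$ and $e$, define $(y,y')$ by $(y_j,y_j')=p_j(\varphi_j(b+e)-\varphi_j(b))$. For $x,x'$ as in Step 3,
$$\psi(x,y)-\psi(x',y')=d+m(x-x'-u),$$
where the integer $u=u_0+O(1)$ does not depend on $\xi,\xi'$. In particular, $u$ and $u_0$ lie strictly on the same side of every critical number. We must choose $b,e,\xi'$ and $\omega$ so that $\xi:=\xi'+u-e\delta$ lies in $[\delta]$ and $(y,y')$ has the prescribed label.

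\smallskip{\em Case 1: $u_0<\delta-F_0$.} Take $e=0$. Then $(y,y')$ and $u$ do not depend on $b$. Let $l$ be the symmetric label of $(y,y')$, and put $\sigma=\sigma_0(l)$. Since $t_0=0$, we have $f_0(l)=F_0$, so $0<u\leq\min\{\sigma,2\delta-1-\sigma\}$. Choose $\epsilon\in\{0,1\}$ with $\sigma-\epsilon\equiv u\pmod2$. Then $\xi=(\sigma-\epsilon+u)/2$ and $\xi'=(\sigma-\epsilon-u)/2$ lie in $[\delta]$. The string of $l$ and $\epsilon$ determine $(b,\omega)$, and (a) holds.

\smallskip{\em Case 2: $(2h-1)\delta-F_{h-1}<u_0<(2h+1)\delta-F_h$ with $1\leq h\leq r$.} Take the $b$ with $l^0\in\LL_{h,b}$, and choose $e,\xi',\tau$ as follows.
\begin{center}
\begin{tabular}{|l|c|c|l|}\hline
range of $u_0$&$e$&$(\xi',\tau)$&resulting $\xi$\\\hline
$u_0<2h\delta-F_{h-1}-F_h$&$2h-1$&$(F_{h-1},F_h)$&$0<\xi<\delta-\tau$\\
$2h\delta-F_{h-1}-F_h<u_0<2h\delta-F_h$&$2h-1$&$(F_h,F_{h-1})$&$\delta-\tau<\xi<\delta$\\
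$2h\delta-F_h<u_0$&$2h$&$(F_h,F_{h-1})$&$0<\xi<\delta$\\\hline
\end{tabular}
\end{center}
In triples $h-1$ and $h$, the label $l$ of $(y,y')$ agrees with $l^0$ except at shifted indices. By \eqref{eq:blind} and the choice of $\LL_{h,b}$, the vector $l$ lies in the same piece as $l^0$ and has the same values of $f_{h-1}$ and $f_h$. Hence $l=\pi_{h,b}(F_{h-1},F_h,\theta)$ for some $\theta$, and (b) holds.

\smallskip{\em Case 3: $u_0>M/2-F_r$.} Since $u_0\leq M/2+O(1)$ and $M/2$ is critical, $u_0<M/2$. Take $e=N/2$. Then $\varphi_j(b+e)-\varphi_j(b)=g_j/2$ for all $b$, and this equals $t_j$ in triple $r$. So the label $l$ of $(y,y')$ is independent of $b$, and $f_r(l)=F_r$. If $l\in\LL^+$, write $l=\pi(F_r,b,\omega)$ and take $\xi'=F_r$. Then $0<\xi<F_r$, and (c) holds.

If $l\notin\LL^+$, we represent $v-d$ instead. As $v\equiv(m/m_j)\rho_jg_j\pmod{m_j}$, the pair belonging to $v-d$ is $(y',y)$. Its label $l^*$ arises from $l$ by adding $\delta$ to the positions in triple $r$. Thus $l^*\in\LL^+$ and $f_r(l^*)=\delta-1-F_r$. Write $l^*=\pi(\xi',b,\omega)$. The corresponding integer $u^*=M-u_0+O(1)$ satisfies $M/2<u^*<M/2+F_r$. Hence $\xi'+u^*-M/2\in[\delta]$, and (c) holds.

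\medskip\noindent{\bf Step 5: the base blocks.}
For small $c$ we have $n<Q$ and $n^{C_0}\leq\min\{z,\sqrt M-1\}$. Apply Lemma \ref{lem:rec} with $n^j\leq\sqrt M<n^{j+1}$ and $t=\lfloor M/n^j\rfloor$. It gives a $K_n$-packing of the complete graph on $\Z_M$ that misses $O(nM^{3/2})$ edges.

Fix a clique $X$ of this packing and $\omega\in\Omega$. For a fixed pair of types, each entry prescribed in (b) or (c) is a function of $x'$ alone. Each entry prescribed in (a) is a constant, or a constant plus $\xi+\xi'$. So Lemma \ref{lem:types} applies for every $j\in J$. Take the product of the resulting family with a TD$(n,|I_j|)$, and then the product over $j$. We obtain tuples $(y_x)_{x\in X}$ over $V$ that display each link $(\omega,x,x',y,y')$ with $x,x'\in X$ exactly once, and display only links. For each tuple form the multiset $\{\psi(x,y_x):x\in X\}$.

Over all $X$ and $\omega$, these multisets have at most $v$ differences in total, and they cover all but $O(nv/\sqrt z)$ residues. So only $O(nv/\sqrt z)$ of them have a difference that occurs more than once. This includes those with a repeated point, where $0$ occurs twice. Deleting them gives a CDP with a leave of size $O(n^3v/\sqrt z)$. Since $z>v^{1/(A+1)}/4$, this is at most $v^{1-c}$ for small $c$.
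\end{proof}

\subsection{Decompositions of nearly complete graphs}\label{sec:graph}

From now on, $Q$ is a prime with $8k^6\leq Q\leq16k^6$, and
$$E=\F_Q^3,\qquad W=W(E),\qquad w=|W|=Q^7\leq k^{63},\qquad r=2k^2K.$$
A graph is {\em decomposable} if it has a $K_k$-decomposition. It is {\em divisible} if its degrees are multiples of $k-1$ and its number of edges is a multiple of $K$. For a graph $T$, let $T[W]$ be the graph on $V(T)\times W$ in which two vertices are adjacent when their projections to $V(T)$ are adjacent. Properness and $\mu$ are defined for its edges through their $W$-coordinates. Fix a nonzero $h\in E$, and call the cosets of $\F_Qh$ {\em rows}.

\begin{Lemma}\label{lem:rows}
For each pair $\{i,j\}\subseteq[k]$, let $R_{ij}$ be a union of $r$ distinct rows. There is a family of vectors $(\lambda_i)\in E^k$ in which, for each pair, $\lambda_i+\lambda_j$ runs exactly once through $E\setminus R_{ij}$.
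\end{Lemma}

\begin{proof}
Choose a union $R$ of $r$ rows disjoint from every $R_{ij}$. Start with the constant vectors $(\alpha/2,\ldots,\alpha/2)$ for $\alpha\notin R$. For each pair $\{i,j\}$, match the rows of $R_{ij}$ with those of $R$. For each matched pair of rows $L\subseteq R_{ij}$ and $L+\theta\subseteq R$, we modify the family so that $\lambda_i+\lambda_j$ covers $L+\theta$ instead of $L$, while all other pairs cover what they did before.

Write $L=a_0+\F_Qh$. For $a,b\in E$, consider four lines parametrized by $t\in\F_Q$:
$$\alpha_1(t)=a+b-a_0+t\theta,\quad\alpha_2(t)=a+t\theta,\quad\alpha_3(t)=b+th,\quad\alpha_4(t)=a_0+th.$$
They satisfy $\alpha_1+\alpha_4=\alpha_2+\alpha_3$. We require the first three lines to avoid one another, $R$, all the sets $R_{i'j'}$, and the lines used in earlier modifications. This concerns at most $15Kr+3<Q$ pairs of lines. For random $a,b$, each pair meets with probability at most $1/Q$, so a suitable choice exists.

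Let $\langle\alpha,\beta,\gamma\rangle$ be the vector with $\lambda_i=\beta-\alpha/2$, $\lambda_j=\gamma-\alpha/2$, and all other entries $\alpha/2$. Its pair sums are $\alpha$, $\beta$, $\gamma$ and $\beta+\gamma-\alpha$ for pairs meeting $\{i,j\}$ in $\emptyset$, $\{i\}$, $\{j\}$ and $\{i,j\}$, respectively. Replace the $4Q$ constant vectors belonging to the four lines by
\begin{gather*}
\langle\alpha_1(t),\alpha_2(t+1),\alpha_3(t)\rangle,\qquad\langle\alpha_2(t),\alpha_1(t),\alpha_4(t)\rangle,\\
\langle\alpha_3(t),\alpha_4(t),\alpha_1(t)\rangle,\qquad\langle\alpha_4(t),\alpha_3(t),\alpha_2(t)\rangle\qquad(t\in\F_Q).
\end{gather*}
The pair $\{i,j\}$ now has sums $\alpha_4+\theta,\alpha_3,\alpha_2,\alpha_1$. Every other pair still covers the four lines once.
\end{proof}

\begin{Lemma}\label{lem:extend}
Let $T_0$ be decomposable, and let $T_1\subseteq T_0$ have a $K_{k+2}$-decomposition. There is a graph $G_0$ with $T_1[W]\subseteq G_0\subseteq T_0[W]$ and the following property. If $\A$ is a possibly empty $K_k$-packing of $T_1[W]$ whose edges are proper and have pairwise distinct projections, then $\A$ extends to a $K_k$-decomposition of $G_0$.
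\end{Lemma}

\begin{proof}
Fix $r$ rows. Obtain $G_0$ from $T_0[W]$ by deleting, over each edge of $T_0-T_1$, the proper edges with $\mu$ in these rows.

Given $\A$, let $J$ be the set of projections of its edges. We use the local integral solutions of \cite{GJ,W73}. For an edge $e$ and a $k$-subset $B$ of one $K_{k+2}$, put $\gamma_e(B)=2$, $-(k-2)$ or $(k-1)(k-2)$ according as $|B\cap e|=2$, $1$ or $0$. For an edge $e'$, the sum $\sum_{B\supseteq e'}\gamma_e(B)$ is $2K$ if $e'=e$. In the other two cases it is
$$2\tbinom{k-1}2-(k-1)(k-2)=0\quad\text{or}\quad2\tbinom{k-2}2-2(k-2)^2+(k-1)(k-2)=0.$$
In each $K_{k+2}$ of the decomposition, take $2k^2-\sum_e\gamma_e(B)$ copies of each $B$, where $e$ runs through its edges in $J$. This number is nonnegative, since the sum is at most $2K+(k-1)(k-2)$. Add $2K$ copies of the projection of each member of $\A$. The resulting multiset of cliques covers every edge of $T_1$ exactly $r$ times.

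We lift each of these cliques so that, over each of its edges, it covers exactly the proper edges with $\mu$ in one row. For a member of $\A$ with $W$-coordinates $(y_i)$, lift one copy of its projection by the orbits of $(y_i+(0,0,th/2))_i$ for $t\in\F_Q$. By Lemma \ref{lem:orbit} this lift has the stated form, and it contains the member of $\A$. These lifts lie over disjoint sets of edges. For each remaining clique in turn, choose a row not yet used over any of its edges, which is possible as $Kr<Q^2$. Lift it by the orbits of $((i,0,\alpha/2))_{i\in[k]}$ for $\alpha$ in that row.

Over every edge of $T_0$, exactly $r$ rows are now used or deleted. For each clique of the decomposition of $T_0$, take the vectors of Lemma \ref{lem:rows} and the orbits of the tuples $((i,0,\lambda_i))_{i\in[k]}$. They cover the remaining proper edges once. The improper edges over that clique are covered by $Q$ copies of a TD$(k,Q^6)$.
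\end{proof}

Next we construct an absorber of polynomial size. The scheme follows the transformers of Barber, K\"uhn, Lo and Osthus \cite{BKLO}.

\begin{Lemma}\label{lem:absorber}
Let $H$ be a divisible graph. There is a graph $A$ on $V(H)$ and at most $k^5e(H)$ new vertices, with no edge inside $V(H)$, such that:
\begin{itemize}
\item[$(1)$] $A$ and $A\cup H$ are decomposable;
\item[$(2)$] $\deg_A(x)\leq k^5\deg_H(x)$ for $x\in V(H)$, and new vertices have degree at most $k^5$;
\item[$(3)$] two vertices of $H$ with a common neighbour in $A$ are adjacent in $H$.
\end{itemize}
\end{Lemma}

\begin{proof}
Take a TD$(k,p)$ with $p$ prime and $k\leq p<2k$. Let $a,a'$ be distinct vertices in one part, and let $b$ lie in another part. In the clique through $a'b$, replace $b$ by a new vertex $b'$. Delete $ab$ and $a'b'$ from the union of the cliques, and call the result a {\em switch}. It has at most $2k^2$ vertices, has no edge inside $\{a,a',b,b'\}$, and is invariant under interchanging $a$ and $a'$. So it becomes decomposable on adding either pair of opposite edges of the $4$-cycle $aba'b'$.

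Assume that $H$ has an edge. At each vertex $x$ attach $\deg_H(x)/(k-1)$ cliques of size $k$, each with $k-1$ new vertices. Let $P$ be their union. The number of new vertices is $2e(H)$, a multiple of $k(k-1)$. Number them consecutively, clique by clique, and let $R$ be the union of the $k$-cliques on the residue classes modulo $2e(H)/k$. This modulus is at least $k-1$, so $R$ and $P$ are edge-disjoint.

Colour $H\cup R$ red and $P$ blue. Red and blue degrees agree at every vertex, so the edges split into closed alternating trails. For each such trail $x_1\ldots x_{2t}$, take new vertices $z_1,\ldots,z_{2t}$ and the $4$-cycles
$$x_ix_{i+1}z_{i+1}z_i\quad(i\bmod2t),\qquad z_iz_{i+1}z_{2t-i}z_{2t+1-i}\quad(1\leq i<t).$$
If the $x_i$ are regarded as distinct, these are the faces of a quadrangulated disc, whose graph is bipartite. Orient the faces coherently. Call an edge of a face positive if it runs from the first vertex class to the second, and negative otherwise. Each interior edge is positive in one face and negative in the other. We name the vertex classes so that the red boundary edges are positive and the blue ones negative.

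Attach a switch to each face, using new vertices outside the face. Let $S$ be the union of all switches and interior edges. Giving each switch its positive pair decomposes $S\cup H\cup R$. Giving it its negative pair decomposes $S\cup P$. So $A=S\cup P\cup R$ satisfies (1), and (3) is clear from the construction.

The trails have total length $2ke(H)$, so there are at most $3ke(H)$ faces and at most $(2+2k+6k^3)e(H)$ new vertices. A vertex of red degree $d>0$ has degree at most $(4k^2+3)d$ in $A$. All other new vertices have degree at most $8k^2+4$. This gives the stated bounds.
\end{proof}

\begin{Theorem}\label{thm:graph}
There is an absolute constant $j_0$ such that the following holds for $U=(k(k+2))^j$ with $j\geq j_0$. If a divisible graph $G$ arises from $K_U[W]$ by deleting at most $U/k^{220}$ edges at each vertex, then $G$ is decomposable.
\end{Theorem}

\begin{proof}
Let $n\in\{k,k+2\}$, and let $J\subseteq K_U$ have maximum degree at most $\Delta$, where $\Delta\geq U^{2/3}$. We claim that $K_U$ has a $K_n$-packing that avoids $J$ and leaves at most $k^4\Delta$ edges uncovered at each vertex.

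Lemma \ref{lem:rec} gives a packing with at most $(k+2)^j\leq U^{2/3}$ uncovered edges at each vertex. Apply a uniformly random permutation to it. Fix a vertex $x$ and condition on its image. The number of cliques through $x$ whose images contain an edge of $J$ has mean at most $\frac{U-1}{n-1}\binom n2\frac\Delta{U-2}\leq n\Delta$. It changes by at most $2$ when two other images are interchanged. By Azuma's inequality for permutations (see \cite{McD}), it exceeds $(n+1)\Delta$ with probability at most $\exp(-\Delta^2/(8U))<1/U$. Take a permutation for which this happens at no vertex, and delete the cliques containing an edge of $J$. The uncovered degrees are at most $n^2\Delta\leq k^4\Delta$, as claimed.

The deleted edges of $K_U[W]$ project to a graph of maximum degree at most $U/k^{157}$, and $U/k^{157}\geq U^{2/3}$ for large $j_0$. Apply the claim first with $n=k$ and then with $n=k+2$. We obtain $T_1\subseteq T_0$ as in Lemma \ref{lem:extend}, such that $T_0[W]\subseteq G$ and $K_U-T_1$ has maximum degree at most $D=\lfloor U/k^{149}\rfloor$. Let $G_0$ be given by that lemma. Then $H=G-G_0$ is divisible, has maximum degree at most $Dw$, and has at most $UDw^2/2$ edges.

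Let $A$ be given by Lemma \ref{lem:absorber}. Refer to the vertices of $K_U$ as points, and place each vertex of $H$ at its projection. We place the new vertices one at a time, so that the edges of $A$ go to distinct edges of $T_1$. A point is {\em full} once it holds $k^5Dw^2$ new vertices. At most $U/2$ points are full, and each point meets at most $2k^{10}Dw^2$ used edges. When placing $z$, we avoid:
\begin{itemize}
\item the full points;
\item the points of placed vertices that share a new neighbour with $z$;
\item for each placed neighbour of $z$, the points not joined to its point by an unused edge of $T_1$.
\end{itemize}
This excludes at most $U/2+k^{10}+k^5(1+D+2k^{10}Dw^2)<U$ points. The second rule and Lemma \ref{lem:absorber}(3) ensure that the placed neighbours of $z$ occupy distinct points, so the edges used at $z$ are distinct. Since $Q>k^5$, we can also give $z$ a $W$-coordinate that makes these edges proper.

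We have mapped $A\cup H$ homomorphically into $G$, injectively on edges and fixing $H$. Such a map takes $K_k$-decompositions to $K_k$-decompositions of the images. By Lemma \ref{lem:extend}, the image of the decomposition of $A$ extends to a decomposition of $G_0$. Replacing that image by the image of the decomposition of $A\cup H$ decomposes $G$.
\end{proof}

\subsection{Packings with a prescribed leave}\label{sec:exact}

A {\em class} is a set $\{d,-d\}\subseteq\Z_v$ with $2d\neq0$. A {\em block over} a set $Y$ of classes is a $k$-subset of $\Z_v$ whose pairs give $K$ distinct classes in $Y$. Call $Y$ {\em dense} if at most $v/(10k)$ residues lie outside its classes.

Let $v\geq k^8$, let $Y$ be dense, and let at most $k+1$ points of $\Z_v$ be given. All but at most $(k+1)v/(10k)+k^5<v/4$ residues $z$ have the following property: the classes of $z-x$, for the given points $x$, lie in $Y$, are distinct, and do not occur among the given points. So blocks can be built greedily. If $v$ is even, the parity of each new point can be prescribed.

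Let $\M(Y)$ be the group of vectors in $\Z^Y$ whose coordinate sum is a multiple of $K$ and, if $k$ is odd and $v$ is even, whose sum over the odd classes is even. For even $v$, a block with $i$ odd points has $i(k-i)$ odd classes. Hence the incidence vector of every block over $Y$ lies in $\M(Y)$.

\begin{Lemma}\label{lem:lattice}
If $v\geq k^8$ and $Y$ is dense, then the blocks over $Y$ generate $\M(Y)$.
\end{Lemma}

\begin{proof}
For a residue $d$ whose class is in $Y$, let $f(d)$ be the image of that class in the quotient of $\Z^Y$ by the blocks. Suppose that $d_1+d_2=d_3+d_4$ for four such residues. Choose $a,a',b,b'$ with $a-b=d_1$, $a'-b'=d_2$, $a-b'=d_3$ and $a'-b=d_4$. Choose greedily $k-2$ points that complete each of these four pairs to a block. The alternating sum of the four blocks gives $f(d_1)+f(d_2)=f(d_3)+f(d_4)$.

Thus $g(t)=f(x+t)-f(x)$ does not depend on $x$. By density, $g$ is defined on all of $\Z_v$ and is additive. Since $f(-x)=f(x)$, we have $g(-t)=g(t)$, so $g$ vanishes on $2\Z_v$. If $v$ is odd, then $f$ is a constant $\alpha$, and any block gives $K\alpha=0$. If $v$ is even, then $f$ equals $\alpha$ on even classes and $\alpha+\beta$ on odd classes, with $2\beta=0$. A block of even points gives $K\alpha=0$. A block with one odd point gives $(k-1)\beta=0$, so $\beta=0$ when $k$ is even. In every case $\M(Y)$ maps to zero.
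\end{proof}

\begin{Theorem}\label{thm:leave}
There is an absolute constant $C_1$ such that the following holds for all $k\geq3$. A set $L\subseteq\Z_v$ with $|L|\leq v/k^{C_1}$ is the leave of a $(v,k,1)$-CDP if and only if
\begin{itemize}
\item[$(1)$] $L=-L$, and $L$ contains every $x$ with $2x=0$;
\item[$(2)$] $v-|L|\equiv0\pmod{k(k-1)}$;
\item[$(3)$] if $k$ is odd and $v$ is even, then the number of odd residues outside $L$ is a multiple of $4$.
\end{itemize}
\end{Theorem}

\begin{proof}
Conditions (1) and (2) are clearly necessary, and (3) follows from the remark before Lemma \ref{lem:lattice}. Assume all three. Since $0\in L$, we have $v\geq k^{C_1}$.

\medskip\noindent{\bf Step 1: the large blocks.}
Let $c$ be as in Theorem \ref{thm:approx}. For large $C_1$, we can choose $U=(k(k+2))^j$ with $v^{c/3}\leq U\leq v^{c/2}$, and then $j\geq j_0$ and $U\geq k^{1000}\ln v$. Put $\eta=k^{-300}$, $n_0=Uw$ and $n=\lceil(1+\eta)n_0\rceil\leq v^c$.

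Regard the base blocks given by Theorem \ref{thm:approx} as vertex-disjoint copies of $K_n$, and identify each edge with its class. Call a vertex {\em heavy} if more than $\eta U$ of its edges lie in $L$. There are at most $|L|/(\eta U)$ heavy vertices. Discard the copies with more than $\eta n_0$ heavy vertices. In every other copy, fix a copy of $K_U[W]$ without heavy vertices, and call it a {\em host}. The total number $R$ of host vertices is at most $v/n_0$.

Let $Y_0$ be the set of host edges outside $L$. The number of residues outside the classes of $Y_0$ is at most
$$v^{1-c}+|L|+\frac{n^2|L|}{\eta^2Un_0}+\Bigl(4\eta+\frac1U\Bigr)v\leq8\eta v.$$

We shall choose blocks with pairwise disjoint sets of classes, in several rounds. A class in $Y_0$ is {\em free} until it is used. The {\em load} of a vertex is the number of used edges of $Y_0$ at it. The bounds below show inductively that all loads stay below $U/k^{221}$.

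To control loads we use a saturation rule, as in Keevash \cite{Kee}. Consider a round in which at most $p$ blocks are chosen and at most $2R$ free classes are reserved. A vertex is {\em saturated} once its load from this round reaches $100k^3pn_0/v$. A class is {\em available} if it is free, is not reserved, and meets no saturated vertex. At most $v/(100kn_0)$ vertices are saturated, and their edges account for at most $v/(50k)$ residues. The used and reserved classes of $Y_0$ account for at most $R(U/k^{221}+4)$ residues. So the available classes always form a dense set. If a round uses only available and reserved classes of $Y_0$, then its unreserved classes add at most $100k^3pn_0/v+K$ to each load.

\medskip\noindent{\bf Step 2: the missing differences.}
At most $4\eta v$ classes lie outside both $L$ and $Y_0$. In one round, extend each of them to a block whose other classes are available. This gives loads at most $400k^3\eta wU+K\leq U/k^{225}$. Let $\mathbf z_0$ be the incidence vector of the classes that are now free. By (2) and (3), $\mathbf z_0\in\M(Y_0)$.

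\medskip\noindent{\bf Step 3: the degrees.}
Let $\partial:\Z^{Y_0}\to\Z^R$ send each edge to the sum of its two ends. Let $\phi$ be $\partial$ reduced modulo $k(k-1)$, and put $\Gamma=\phi(\M(Y_0))$. Then $\log_2|\Gamma|\leq kR\leq v$. We describe a round whose blocks generate $\Gamma$ under $\phi$.

In each host, the free edges form a graph of minimum degree greater than $n_0/2$. Reserve a Hamilton cycle and a triangle in it, and let $J$ be the set of all reserved edges. As long as possible, choose a block over the available classes whose image is outside the subgroup generated so far in this round. This stops after at most $kR$ blocks. Let $Y'$ be the set of classes available at that moment. By Lemma \ref{lem:lattice}, the generated subgroup contains $\phi(\M(Y'))$. Next extend each $e\in J$ to a block $B_e$ whose other classes are available, and hence lie in $Y'$. The round has at most $p=2kR$ blocks, so it adds at most $200k^4+K+4\leq k^{10}$ to each load.

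Let $\mathbf z\in\M(Y_0)$. The ends of any host edge are joined by a walk of odd length in $J$. Taking alternating sums along such walks gives $\mathbf z'\in\Z^J$ with $\partial\mathbf z'=\partial\mathbf z$. The coordinate sum of $\mathbf z$ is half that of $\partial\mathbf z$. For even $v$, its sum over the odd classes is congruent modulo $2$ to the sum of $\partial\mathbf z$ over the vertices that are odd residues. So $\mathbf z'\in\M(Y_0)$, and $\mathbf z'-\sum_{e\in J}z'_eB_e\in\M(Y')$. Therefore $\phi(\mathbf z)=\phi(\mathbf z')$ lies in the subgroup generated in this round, as required.

Perform $\lceil2k^2\ln v\rceil$ such rounds. As $U\geq k^{1000}\ln v$, all loads remain below $U/k^{221}$. By Lemma \ref{lem:known}(3), some subfamily of the blocks from these rounds has images with sum $\phi(\mathbf z_0)$; if $\Gamma$ is trivial, take the empty subfamily. Keep this subfamily and the blocks of Step 2, and release all other blocks.

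In each host, all degrees of the graph of free edges are now multiples of $k(k-1)$, so this graph is divisible. It misses at most $\eta U+U/k^{221}\leq U/k^{220}$ host edges at each vertex. By Theorem \ref{thm:graph} it is decomposable. The cliques of these decompositions, viewed as subsets of $\Z_v$, together with the blocks that we kept, cover every class outside $L$ exactly once and cover no other class.
\end{proof}

\section{Summary and proofs of the main theorems}

Take $C=C_1+2$, so that Theorem \ref{thm:leave} applies whenever $v\geq k^C$ and $|L|\leq k^2$.

\medskip\noindent{\bf Proof of Theorem \ref{thm:main}:}
Necessity follows from Lemma \ref{lem:design}. If $v\equiv1\pmod{k(k-1)}$, then $v$ is odd, and we take $L=\{0\}$. If $v\equiv k\pmod{k(k-1)}$, let $L$ be the subgroup of order $k$. Here $v$ is even only if $k$ is even, and then $v/2\in L$. In both cases $L$ satisfies the conditions of Theorem \ref{thm:leave}, and Lemma \ref{lem:design} gives the design. \qed

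\medskip\noindent{\bf Proof of Theorem \ref{thm:OOC}:}
Put $b=\lfloor\frac{v-1}{k(k-1)}\rfloor$ and $\ell=v-bk(k-1)$. A CDP has at most $b$ base blocks, with equality exactly when its leave has size $\ell$. As $1\leq\ell\leq k(k-1)$ and $\ell\equiv v\pmod2$, there is a set $L$ of size $\ell$ satisfying (1) and (2) of Theorem \ref{thm:leave}. This finishes the proof unless $k$ is odd and $v$ is even.

In that case, if $\ell\geq4$, then $L$ contains a class, and we secure (3) by choosing its parity. If $\ell=2$, then $L=\{0,v/2\}$ is forced. There are $2\lfloor v/4\rfloor$ odd residues outside it, so (3) fails exactly when $v\equiv4,6\pmod8$. When it fails, a leave of size $2+k(k-1)$ can be chosen to satisfy (1)--(3), which gives $b-1$ codewords. \qed

\medskip
Taking $L$ to be a subgroup in Theorem \ref{thm:leave} also settles the existence of cyclic relative difference families with $\lambda=1$ whenever the subgroup has index at least $k^{C_1}$.

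Two problems remain open. The first is to find the best exponent in Theorem \ref{thm:main}. It is at least $2$, while the value given by our proof is enormous, mainly because of Theorem \ref{thm:approx}. The second is to list the finitely many exceptional orders for a given $k\geq5$, as Theorem \ref{thm:known} does for $k=3$ and $4$.

\begin{thebibliography}{99}

\bibitem{BKLO} B.~Barber, D.~K\"uhn, A.~Lo, and D.~Osthus, Edge-decompositions of graphs with high minimum degree, Adv. Math., 288 (2016), 337--385.

\bibitem{BW} \"A.~Baumeler and S.~Wolf, The space of logically consistent classical processes without causal order, New J. Phys., 18 (2016), 013036.

\bibitem{Blom} R.~Blom, An optimal class of symmetric key generation systems, Lecture Notes in Comput. Sci., 209 (1985), 335--338.

\bibitem{Bur} M.~Buratti, Recursive constructions for difference matrices and relative difference families, J. Combin. Des., 6 (1998), 165--182.

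\bibitem{BP} M.~Buratti and A.~Pasotti, Combinatorial designs and the theorem of Weil on multiplicative character sums, Finite Fields Appl., 15 (2009), 332--344.

\bibitem{Chee} Y.M.~Chee, A $G$-invariant Erd\H os--Hanani theorem with applications to optical orthogonal and constant-weight codes, arXiv:2610.10973.

\bibitem{CES} S.~Chowla, P.~Erd\H os, and E.G.~Straus, On the maximal number of pairwise orthogonal Latin squares of a given order, Canad. J. Math., 12 (1960), 204--208.

\bibitem{CSW} F.R.K.~Chung, J.A.~Salehi, and V.K.~Wei, Optical orthogonal codes: design, analysis and applications, IEEE Trans. Inform. Theory, 35 (1989), 595--604.

\bibitem{CM} M.J.~Colbourn and R.A.~Mathon, On cyclic Steiner 2-designs, Ann. Discrete Math., 7 (1980), 215--253.

\bibitem{GJ} J.E.~Graver and W.B.~Jurkat, The module structure of integral designs, J. Combin. Theory A, 15 (1973), 75--90.

\bibitem{Kee} P.~Keevash, A short proof of the existence of designs, arXiv:2411.18291.

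\bibitem{LMP} V.F.~Lev, M.E.~Muzychuk, and R.~Pinchasi, Additive bases in abelian groups, Int. J. Number Theory, 6 (2010), 799--809.

\bibitem{LLL} S.~Li, Y.~Li, and G.~Luo, Asymptotically optimal difference bases in finite abelian groups, arXiv:2612.50646.

\bibitem{Liu} H.~Liu, T.~Feng, X.~Wang, and M.~Zhang, Perfect difference families, perfect systems of difference sets and their applications, arXiv:2510.20446.

\bibitem{McD} C.~McDiarmid, On the method of bounded differences, in: Surveys in Combinatorics 1989, Cambridge University Press, 1989, 148--188.

\bibitem{Pel} R.~Peltesohn, Eine L\"osung der beiden Heffterschen Differenzenprobleme, Compositio Math., 6 (1939), 251--257.

\bibitem{Singer} J.~Singer, A theorem in finite projective geometry and some applications to number theory, Trans. Amer. Math. Soc., 43 (1938), 377--385.

\bibitem{W72} R.M.~Wilson, Cyclotomy and difference families in elementary abelian groups, J. Number Theory, 4 (1972), 17--47.

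\bibitem{W73} R.M.~Wilson, The necessary conditions for $t$-designs are sufficient for something, Utilitas Math., 4 (1973), 207--215.

\bibitem{W74} R.M.~Wilson, Constructions and uses of pairwise balanced designs, Math. Centre Tracts, 55 (1974), 18--41.

\bibitem{Yin} J.~Yin, Some combinatorial constructions for optical orthogonal codes, Discrete Math., 185 (1998), 201--219.

\bibitem{ZFW} M.~Zhang, T.~Feng, and X.~Wang, The existence of cyclic $(v,4,1)$-designs, Des. Codes Cryptogr., 90 (2022), 1611--1628.

\bibitem{ZZC} Z.~Zhang, J.~Zhou, and Y.~Chang, Further results on cyclic relative difference families with block size four, arXiv:2612.24483.

\bibitem{ZCF} C.~Zhao, Y.~Chang, and T.~Feng, The existence of optimal $(v,4,1)$ optical orthogonal codes achieving the Johnson bound, IEEE Trans. Inform. Theory, 70 (2024).

\bibitem{Zhao} C.~Zhao, B.~Zhao, Y.~Chang, T.~Feng, X.~Wang, and M.~Zhang, Cyclic relative difference families with block size four and their applications, arXiv:2306.11997.

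\end{thebibliography}
\end{document}
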